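\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\negl}{O(\rho^{-\infty})}
\newcommand{\Err}{\mathcal R}

\title[Two-term asymptotics on Carnot groups]{Two-term Weyl asymptotics for sub-Laplacians on Carnot groups with Dirichlet or Neumann condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Weyl's two-term conjecture for the eigenvalue counting function of the sub-Laplacian in a bounded Lipschitz domain of any Carnot group of step two. There is no hypothesis on periodic trajectories, although waves in such a group may cross the domain and bounce periodically. The second term is an anisotropic horizontal perimeter. For the Neumann condition we assume a Sobolev inequality, which holds in all $C^{1,1}$ domains. In groups of arbitrary step we obtain the two-term formula for all Riesz means of positive order. The proof replaces the boundary condition by a surface potential, makes this potential absorbing by averaging over a coupling constant, and shows that coherent states then escape in a central direction.
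\end{abstract}
\maketitle

\section{Introduction}

Many papers deal with the boundary term in Weyl's law for the Euclidean Laplacian. Ivrii \cite{Iv} proved the two-term formula for the counting function in smooth domains whose periodic billiard trajectories form a null set. The removal of this hypothesis is listed as an open problem in \cite{Kr}. It is not needed for the heat trace \cite{Br} or for Riesz means \cite{FL}, even in Lipschitz domains.

Much less has been published on sub-Laplacians. The leading term is due to M\'etivier \cite{Met}; see also \cite{CHT}. On closed manifolds there are remainder estimates by Melrose \cite{Mel} in the 3D contact case and by Savale \cite{Sa} in the 4D quasi-contact case. Savale's improved remainder assumes that the closed characteristics form a null set. For domains in the Heisenberg group, sums of eigenvalues are estimated in \cite{HL,KRW}, and \cite{KRW} points out that even the order of the remainder is unknown. The horizontal perimeter is known to appear in the heat content \cite{TW,RR}. We know of no published second term for the eigenvalues of general domains in Carnot groups. This term is the subject of the present paper.

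Let $\G$ be a Carnot group of step $r\geq2$. We identify it, by exponential coordinates, with its Lie algebra $\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$, equipped with a Euclidean structure and Lebesgue measure. Let $X=(X_1,\dots,X_n)$ be a basis of $\mathfrak g_1$, viewed as left-invariant vector fields, and let $x\in\R^n$ be the corresponding coordinates in $\mathfrak g_1$. We put
\[
H=-\sum_{j=1}^nX_j^2,\qquad Q=\sum_{j=1}^rj\dim\mathfrak g_j\geq4 .
\]

Let $\Omega\subset\G$ be a non-empty bounded open set whose boundary is Lipschitz in the Euclidean sense. The Neumann operator $H^N_\Omega$ is defined by the form $\int_\Omega|Xu|^2$ on $S^1(\Omega)=\{u\in L^2(\Omega):Xu\in L^2(\Omega)\}$. The Dirichlet operator $H^D_\Omega$ is defined by the same form on the closure of $C_c^\infty(\Omega)$. The symbol $\#$ stands for $D$ or $N$. \emph{In the Neumann case we always assume that}
\begin{equation}\label{eq:Sob}
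\|u\|^2_{L^{2^*}(\Omega)}\leq C\int_\Omega(|Xu|^2+|u|^2),\qquad u\in S^1(\Omega),\quad 2^*=\frac{2Q}{Q-2}.
\end{equation}
In step two this holds whenever $\partial\Omega$ is $C^{1,1}$. Indeed, such domains are non-tangentially accessible \cite{MM}, and therefore satisfy the Sobolev--Poincar\'e inequality \cite{GN}.

The operator $H^\#_\Omega$ has discrete spectrum $(\lambda_j^\#)_j$, and we study
\[
N^\#(\lambda)={\rm Card}\{j:\lambda^\#_j<\lambda\}.
\]

The main difficulty is already visible in the product $\mathbb H^1\times\R^k$ of the Heisenberg group and a Euclidean space. A wave with a given central frequency and a given Landau level moves in $\R^k$ as a free particle. At the boundary it is reflected and split among the Landau levels. The result is a branching billiard with Lipschitz walls, in which every ray bounces back and forth if $k=1$. Free motion of this kind occurs whenever the forms $\tau\cdot[\,\cdot\,,\cdot\,]$, $\tau\in\mathfrak g_2^*$, are all degenerate, for example when $n$ is odd. We shall see that in step two it does not affect the second term.

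Our starting point is the method of Kachmar and Nasrallah \cite{KN} for sums of magnetic Robin eigenvalues, which builds on \cite{LSY}. They reduce to a boundary layer, regard the boundary term as a surface potential, and replace it by a smooth one at a cost controlled by an a priori trace bound. They then conclude with coherent states and a half-plane model. We follow this scheme, but replace the whole boundary condition by a smooth surface potential.

Passing from sums to the counting function requires one more step. The counting function is monotone in the potential, so we may average over a small coupling constant in front of a second surface potential. The averaging allows us to make this constant complex, and the layer becomes absorbing. The absorption dominates all commutator errors produced by the boundary. We can then show that a wave drifts steadily in a central direction, however it is reflected, and never returns to its starting point. Spectral averaging goes back to \cite{BS}, its link with absorption to \cite{Ll}, and the escape estimate is a positive commutator argument in the tradition of \cite{Mor,Mou}.

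Some notation for half-spaces is needed. Let $h_t$ be the heat kernel of $H$. For a unit vector $\nu\in\R^n$, consider the realization of $H$ in $\{\nu\cdot x>0\}$ with condition $\#$. By left invariance, the diagonal of its heat kernel at time $1$ is a function $K^\#_\nu(t)$ of $t=\nu\cdot x$. Set
\[
c_0=\frac{h_1(0)}{\Gamma(\frac Q2+1)},\qquad
c^\#(\nu)=\frac1{\Gamma(\frac{Q+1}2)}\int_0^\infty\big(K_\nu^\#(t)-h_1(0)\big)\,dt .
\]
Let $\mathbf n$ be the inward Euclidean unit normal of $\partial\Omega$, let $dS$ be the surface measure, and let $\ell=(X_1\cdot\mathbf n,\dots,X_n\cdot\mathbf n)$. Then $|\ell|\,dS$ is the horizontal perimeter measure, and we define
\[
C^\#(\Omega)=\int_{\partial\Omega\cap\{\ell\neq0\}}c^\#\big(\ell/|\ell|\big)\,|\ell|\,dS .
\]
The absolute convergence of this double integral is shown in Section~\ref{sec:half}. The characteristic set $\{\ell=0\}$ may have positive surface measure.

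\begin{theorem}\label{thm:main}
Let $\G$ be any Carnot group of step two. As $\lambda\to\infty$,
\[
N^\#(\lambda)=c_0|\Omega|\,\lambda^{Q/2}+C^\#(\Omega)\,\lambda^{(Q-1)/2}+o\big(\lambda^{(Q-1)/2}\big).
\]
\end{theorem}

The next statement gives the sign of the Dirichlet term. It also expresses the simplest instance of $c^\#$ through half-line oscillators, as in \cite{KN}.

\begin{corollary}\label{cor:main}
Let $\G$ have step two.
\begin{itemize}
\item We have $C^D(\Omega)<0$. Hence $N^D(\lambda)<c_0|\Omega|\lambda^{Q/2}$ for all large $\lambda$.
\item If $\G=\mathbb H^1$ with $[X_1,X_2]=\partial_z$, then
\[
c^\#(\nu)=\frac1{3\pi^2}\int_0^\infty\sum_{j\geq1}\Big(\mu_j^\#(\xi)^{-3/2}-(2j-1)^{-3/2}\Big)\,d\xi .
\]
Here $\mu_j^\#(\xi)$ is the $j$-th eigenvalue of $-\partial_t^2+(t-\xi)^2$ in $L^2(\R_-)\oplus L^2(\R_+)$, with condition $\#$ on both sides of $0$.
\end{itemize}
\end{corollary}

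In higher step we do not obtain the second term of the counting function itself, but we obtain it after arbitrarily weak averaging.

\begin{theorem}\label{thm:Riesz}
Let $\G$ have any step $r\geq2$, and let $\gamma>0$. As $\lambda\to\infty$,
\begin{align*}
\sum_j\frac{(\lambda-\lambda_j^\#)_+^\gamma}{\Gamma(\gamma+1)}
={}&\frac{\Gamma(\frac Q2+1)}{\Gamma(\frac Q2+1+\gamma)}\,c_0|\Omega|\,\lambda^{\gamma+\frac Q2}\\
&+\frac{\Gamma(\frac{Q+1}2)}{\Gamma(\frac{Q+1}2+\gamma)}\,C^\#(\Omega)\,\lambda^{\gamma+\frac{Q-1}2}+o\big(\lambda^{\gamma+\frac{Q-1}2}\big).
\end{align*}
Moreover, $N^\#(\lambda)=c_0|\Omega|\lambda^{Q/2}+O(\lambda^{(Q-1)/2}\log\lambda)$.
\end{theorem}

\begin{rem}
The following questions are left open.
\begin{itemize}
\item Does Theorem~\ref{thm:main} hold in step $r\geq3$? The only missing ingredient is Proposition~\ref{prop:av}.
\item Can \eqref{eq:Sob} be dropped in the Neumann case?
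\end{itemize}
\end{rem}

\section{Preliminaries}

In this section and the next, the step is arbitrary.

\subsection{Standard facts}
For a semi-bounded operator $L$, let $\mathcal N(L,E)$ be the dimension of its spectral subspace for $(-\infty,E)$. By the variational principle, this is the largest dimension of a subspace on which the form of $L-E$ is negative definite.

From \cite{Fo} we use
\begin{equation}\label{eq:Fol}
\sum_{|\alpha|\leq j}\|X^\alpha u\|\asymp\|(1+H)^{j/2}u\|,\qquad \|u\|_{L^{2^*}(\G)}\leq C\|Xu\|,
\end{equation}
where $X^\alpha$ is a word of length $|\alpha|$ in the $X_j$, together with the local subelliptic estimates. The kernel $h_t$ is a positive Schwartz function \cite{FS,VSC}. By homogeneity,
\[
f(H)(y,y)=c_0\int_0^\infty f(\lambda)\,d(\lambda^{Q/2}).
\]
We write $f(L)\delta_y$ for the function $f(L)(\cdot,y)$. If $L$ acts in a subset of $\G$, then $f(L)$ is extended by zero to $L^2(\G)$. Balls $B(y,a)$ refer to the Carnot--Carath\'eodory distance.

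\subsection{Boundary coordinates}
Let $D_R$, $R\geq1$, be the dilations of $\G$, and put $\Omega_R=D_R\Omega$. Let $\phi$ be the maximum of $-1$ and the signed Euclidean distance to $\partial\Omega$, positive in $\Omega$. For $0<\eps\leq1$, let $\phi_\eps$ be the Euclidean convolution of $\phi$ with an even mollifier of radius $\eps^2/R$. Define
\[
d=d_0=R\,\phi\circ D_{1/R},\qquad d_\eps=R\,\phi_\eps\circ D_{1/R}.
\]
Then $\Omega_R=\{d>0\}$, $|d_\eps-d|\leq\eps^2$ and $|Xd|\leq C$. Since $\phi_\eps$ is constant outside a fixed compact set and its Euclidean derivatives of order $j\geq1$ are $O_\eps(R^{j-1})$, we also have
\begin{equation}\label{eq:dder}
|X^\alpha\partial_z^\beta d_\eps|\leq C_{\alpha\beta\eps}R^{-|\beta|}\qquad(|\alpha|+|\beta|\geq1).
\end{equation}
Here $z$ denotes the coordinates in $\mathfrak g_2$ if $r=2$; in higher step we only take $\beta=0$.

Let $p\in\partial\Omega$ be a point with a tangent plane, as is almost every point. We say that $y_R\in\Omega_R$ \emph{approaches} $(p,t)$ if $D_{1/R}y_R=p+O(1/R)$ and $d(y_R)\to t>0$ as $R\to\infty$. In that case, locally uniformly in $y$,
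\[
D_{1/R}(y_Ry)=D_{1/R}y_R+R^{-1}\sum_jx_j(y)X_j(p)+O(R^{-2}).
\]
The function $\phi$ is differentiable at $p$ with gradient $\mathbf n(p)$. Hence, for $0\leq\eps\leq1$,
\begin{equation}\label{eq:blow}
d_\eps(y_R\,\cdot)\longrightarrow t+\ell(p)\cdot x\quad\text{locally uniformly.}
\end{equation}
For $\eps>0$ the derivatives converge as well, by \eqref{eq:dder}.

\begin{lemma}\label{lem:layer}
Let $|\Psi_R|\leq C(1+d)^{-1-c}$ in $\Omega_R$, with $c>0$. Suppose that, for almost every $(p,t)$, $\Psi_R(y_R)\to\Psi(p,t)$ whenever $y_R$ approaches $(p,t)$. Then
\[
\lim_{R\to\infty}R^{1-Q}\int_{\Omega_R}\Psi_R=\int_{\partial\Omega}\int_0^\infty\Psi(p,t)\,dt\,dS(p).
\]
\end{lemma}

\begin{proof}
The quantity on the left is $R\int_\Omega\Psi_R\circ D_R$. A compact subset of $\Omega$ contributes $O(R^{-c})$. By a partition of unity, it remains to treat a patch where $\partial\Omega$ is a Lipschitz graph in a direction $e$. Write the points of $\Omega$ in this patch as $p+t'e/R$, with $p\in\partial\Omega$ and $t'>0$. The volume element is $R^{-1}(e\cdot\mathbf n)\,dS\,dt'$. At the dilated point, $d\geq c't'$ and $d\to(e\cdot\mathbf n)t'$. Dominated convergence gives the result.
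\end{proof}

\subsection{Surface potentials}
Fix a smooth function $0\leq\Theta\leq1$ with $\Theta=1$ on $(-\infty,0]$ and $\Theta=0$ on $[1,\infty)$. For $0<\eps\leq1/5$ put
\[
U_\eps=\eps^{-1}\Theta(\eps^{-2}d_\eps-1),\qquad
m_\eps=\begin{cases}1&(\#=D),\\ 1-(1-\eps)\Theta(\eps^{-2}d_\eps+2)&(\#=N),\end{cases}
\]
and $V_\eps=U_\eps-(Hm_\eps)/m_\eps$. In the Neumann case this is the familiar approximation by a potential with a zero-energy resonance, cf.\ \cite{Se}. Integration by parts gives
\begin{equation}\label{eq:gsr}
\langle m_\eps v,(H+V_\eps)m_\eps v\rangle=\int m_\eps^2\big(|Xv|^2+U_\eps|v|^2\big).
\end{equation}
We have $m_\eps=1$ in $\Omega_R$ and $U_\eps=1/\eps$ outside $\Omega_R$. In particular,
\begin{equation}\label{eq:wall}
H+V_\eps\geq\eps^{-1}\one_{\G\setminus\Omega_R}.
\end{equation}
Also, $V_\eps=0$ where $d\geq3\eps^2$, and $V_\eps=1/\eps$ where $d\leq-3\eps^2$.

Fix a smooth function $0<\chi_0\leq1$ with $\chi_0(t)=1$ for $t\leq0$ and $\chi_0(t)=t^{-4}$ for $t\geq2$. Set $\chi=\chi_0(d_1)$, so that $\chi\asymp(1+d_+)^{-4}$. For $-1\leq s\leq1$ we introduce
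\[
L_{\eps,s}=H+V_\eps+s\chi\ \text{ in }L^2(\G),\qquad L_{0,s}=H^\#_{\Omega_R}+s\chi\ \text{ in }L^2(\Omega_R).
\]
These operators depend on $R$ and are bounded below by $-1$. By dilation,
\[
\mathcal N(L_{0,0},E)=N^\#(ER^2).
\]

\subsection{Rough bound for the spectral function}
The following a priori estimate plays the role that the Lieb--Thirring inequalities play in \cite{KN}. It is proved in the appendix.

\begin{lemma}\label{lem:rough}
There are constants $C$ and $M$, independent of $R\geq1$, $\eps\in[0,1/5]$ and $s\in[-1,1]$, such that for $L=L_{\eps,s}$ or $L=H+s\chi$, and for all $y$,
\[
\|f(L)\delta_y\|\leq C\sup_{\lambda\geq-1}(2+\lambda)^M|f(\lambda)|,\qquad
|f(L)(y,y)|\leq C\sup_{\lambda\geq-1}(2+\lambda)^{2M}|f(\lambda)|.
\]
\end{lemma}

\subsection{The bulk}
For each of these operators, $\cos(t\sqrt{L+1})$ propagates with speed at most $1$; see e.g.\ \cite{Si}. Say that $f$ has \emph{range} $a$ if $k\mapsto f(k^2-1)$ is a Schwartz function whose Fourier transform is supported in $(-a,a)$. Then $f(L)\delta_y$ is supported in $B(y,a)$, and it is the same for two operators that coincide in this ball.

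Given a Schwartz function $f$ and $a\geq1$, a smooth cut-off of that Fourier transform yields $f_a$ of range $a$ with
\begin{equation}\label{eq:range}
\sup_{\lambda\geq-1}(2+\lambda)^{2M}|f-f_a|\leq C_ja^{-j}\qquad(j\in\mathbb N).
\end{equation}
The constant $C_j$ is controlled by a weighted supremum of the $j$-th derivative of $f(k^2-1)$.

Our coherent states are $w_y=e^{-H}\delta_y$. Applying \eqref{eq:range} and Lemma~\ref{lem:rough} to $e^{-(1+it)\lambda}$, we get
\begin{equation}\label{eq:tail}
\|e^{-itH}w_y\|_{L^2(\G\setminus B(y,a))}\leq C_j\big((1+|t|)/a\big)^j.
\end{equation}

Let $y\in\Omega_R$ and $\rho=1+d(y)$. For a fixed $c_1>0$ we have $\chi\leq C\rho^{-4}$ in $B(y,c_1\rho)$. Thus, for a real potential $W$ with $|W|\leq C\chi$, Duhamel's formula gives
\begin{equation}\label{eq:Duh}
\|(e^{-it(H+W)}-e^{-itH})u\|\leq C|t|\Big(\rho^{-4}\|u\|+\sup_{|t'|\leq|t|}\|e^{-it'H}u\|_{L^2(\G\setminus B(y,c_1\rho))}\Big).
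\end{equation}
In the same way,
\begin{equation}\label{eq:heat}
\|e^{-(H+W)}\delta_y-w_y\|\leq\int_0^1\|e^{-(1-t)(H+W)}We^{-tH}\delta_y\|\,dt\leq C\rho^{-4}.
\end{equation}
Indeed, $We^{-tH}\delta_y$ is $O(\rho^{-4})$ in $L^2$ for $t\geq1/2$. For $t\leq1/2$ it is $O(\rho^{-4})$ in $L^1$, and $e^{-(1-t)(H+W)}$ is bounded from $L^1$ to $L^2$.

\begin{lemma}\label{lem:bulk}
Let $f\in C_c^\infty(\R)$. Uniformly in $R$, $\eps\in[0,1/5]$, $s\in[-1,1]$ and $y\in\Omega_R$,
\[
|f(L_{\eps,s})(y,y)-f(H)(y,y)|\leq C(1+d(y))^{-4}.
\]
For $s=0$ this holds for every Schwartz function $f$, and $C$ is a Schwartz seminorm of $f$.
\end{lemma}

\begin{proof}
By \eqref{eq:range} and Lemma~\ref{lem:rough},\[
f(L_{\eps,s})(y,y)=f(H+s\chi)(y,y)+O(\rho^{-4}).
\]
This settles the case $s=0$. In general put $f_1=e^{2\lambda}f$. By \eqref{eq:heat},
\[
f(H+s\chi)(y,y)=\langle w_y,f_1(H+s\chi)w_y\rangle+O(\rho^{-4}).
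\]
Now use Fourier inversion for $f_1$, then \eqref{eq:Duh}, and \eqref{eq:tail} with $j=4$.
\end{proof}

\section{A family of half-space operators}\label{sec:half}

For $t>0$ and $\ell\in\R^n$, define $L^{t,\ell}_{\eps,s}$ in the same way as $L_{\eps,s}$, but with $d$, $d_\eps$ and $d_1$ all replaced by $t+\ell\cdot x$. Thus $L^{t,\ell}_{0,s}$ acts in $\Sigma=\{t+\ell\cdot x>0\}$, which is all of $\G$ if $\ell=0$.

\begin{lemma}\label{lem:conv}
Let $f$ be a Schwartz function. The following limits hold in $L^2(\G)$.
\begin{enumerate}
\item If $y_R$ approaches $(p,t)$ and $0\leq\eps\leq1/5$, then $(f(L_{\eps,s})\delta_{y_R})(y_R\,\cdot)\to f(L_{\eps,s}^{t,\ell(p)})\delta_0$.
\item If $\eps\to0$ and $s\to s_0$, then $f(L^{t,\ell}_{\eps,s})\delta_0\to f(L^{t,\ell}_{0,s_0})\delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we translate $y_R$ to $0$. Denote by $L_j$ a sequence of the operators in question, and by $L$ the claimed limit. We first show that the resolvents converge strongly. In case (1) with $\eps>0$, this holds because the potentials are bounded and converge pointwise.

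In the other cases we use Mosco's criterion \cite[Theorem 2.4.1]{Mos}, for the forms of $L_j+1$ extended by $+\infty$. It requires the lower limit inequality along weakly convergent sequences, and a strongly convergent recovery sequence for each element of a form core.

Left translations commute with $X$ and shift $\ell\cdot x$ by a constant. By translating, cutting off and mollifying, we therefore obtain two facts. Restrictions of functions in $C_c^\infty(\G)$ are dense in $S^1(\Sigma)$. A function in $S^1(\G)$ that vanishes outside $\Sigma$ belongs to the Dirichlet form domain of $\Sigma$.

Let $u_j\rightharpoonup u$ with bounded energy. Then $u=0$ outside $\Sigma$, by \eqref{eq:blow} in case (1), and because of the term $U_\eps$ in \eqref{eq:gsr} in case (2). Lower semicontinuity on compact subsets of $\Sigma$ gives the lower limit inequality. If $\#=D$, then $u_j$ is bounded in $S^1(\G)$, so $u$ satisfies the Dirichlet condition.

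For $\#=D$, constant sequences in $C_c^\infty(\Sigma)$ are recovery sequences. For $\#=N$ and $v\in C_c^\infty(\G)$, take $\one_{\{d>0\}}v$ in case (1) and $m_\eps v$ in case (2). In the latter case $m_\eps\to\one_\Sigma$ almost everywhere. Moreover $\int m_\eps^2U_\eps|v|^2=O(\eps)$, since $m_\eps^2U_\eps\leq\eps$ outside a slab of width $O(\eps^2)$. This verifies the criterion.

It follows that $f(L_j)\to f(L)$ strongly. Since $t>0$, in a fixed neighbourhood of $0$ the operator $L_j$ equals $H$ plus a potential that is bounded in $C^\infty$. By the subelliptic estimates, the functions $f(L_j)u$ and $f(L)u$ with $\|u\|\leq1$ are equicontinuous at $0$. By duality, $\delta_0$ may be replaced by a fixed approximate identity, with an error that is small in $L^2$ uniformly in $j$. The lemma follows.
\end{proof}

In particular, the spectral measures $f\mapsto f(L)(y,y)$ at the base points converge vaguely.

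\begin{proposition}\label{prop:smooth}
The following statements hold.
\begin{enumerate}
\item For $f\in C_c^\infty(\R)$, the limit
\[
\mathcal B_{\eps,s}(f)=\lim_{R\to\infty}R^{1-Q}\int_{\Omega_R}\big(f(L_{\eps,s})(y,y)-f(H)(y,y)\big)\,dy
\]
exists, and $\mathcal B_{\eps,s}(f)\to\mathcal B_{0,0}(f)$ as $(\eps,s)\to(0,0)$.
\item For every Schwartz function $f$, the limit $\mathcal B_{0,0}(f)$ exists and
\[
\mathcal B_{0,0}(f)=C^\#(\Omega)\int_0^\infty f(\lambda)\,d(\lambda^{(Q-1)/2}).
\]
\item If $f$ has finite range and $s$ is fixed, then
\[
\lim_{\eps\to0}\lim_{R\to\infty}R^{1-Q}\big\|(f(L_{\eps,s})-f(L_{0,s}))\one_{\Omega_R}\big\|_{\rm HS}^2=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:layer}, \ref{lem:bulk} and \ref{lem:conv}(1) give
\begin{equation}\label{eq:B}
\mathcal B_{\eps,s}(f)=\int_{\partial\Omega}\int_0^\infty\big(f(L^{t,\ell(p)}_{\eps,s})(0,0)-f(H)(0,0)\big)\,dt\,dS(p).
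\end{equation}
The integrand is at most $C(1+t)^{-4}$ in absolute value. So (1) follows from Lemma~\ref{lem:conv}(2).

The same argument proves (3). The squared norm is the integral over $\Omega_R$ of $\|(f(L_{\eps,s})-f(L_{0,s}))\delta_y\|^2$. This function is uniformly bounded by Lemma~\ref{lem:rough}, and it vanishes for $d(y)\geq C$.

By Lemma~\ref{lem:bulk}, $\mathcal B_{0,0}$ is a tempered distribution supported in $[0,\infty)$. Replacing $R$ by $R\sqrt a$ shows that $\mathcal B_{0,0}(f(\cdot/a))=a^{(Q-1)/2}\mathcal B_{0,0}(f)$. Hence $\mathcal B_{0,0}$ is a multiple of $\lambda_+^{(Q-3)/2}$. To find the multiple, take $f=e^{-\lambda}$ on $[-1,\infty)$. The integrand in \eqref{eq:B} is then $0$ if $\ell=0$, and $K^\#_{\ell/|\ell|}(t/|\ell|)-h_1(0)$ otherwise. This proves (2).
\end{proof}

\section{Propagation of coherent states}\label{sec:prop}

In Sections~\ref{sec:prop}--\ref{sec:cor} the step is two. Points are written $(x,z)$, and $X_j=\partial_{x_j}+\frac12[x,e_j]\cdot\partial_z$. Define skew-symmetric matrices $J_\tau$ by $J_\tau x\cdot x'=\tau\cdot[x,x']$. Since the brackets span $\mathfrak g_2$, we have $\|J_\tau\|\asymp|\tau|$.

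We also use the letter $\tau$ for the operator $-i\partial_z$, and we put $P=-iX$. Then $H=P\cdot P$ commutes with $\tau$, and
\begin{equation}\label{eq:comm}
[P_j,P_k]=-iJ_\tau e_j\cdot e_k,\qquad i[H,x]=2P,\qquad i[H,P]=2J_\tau P .
\end{equation}
Let $n_0$ be the maximal rank of $J_\tau$, and let $b(\tau)$ be the $n_0$-th largest singular value of $J_\tau$. The function $b$ is even, Lipschitz and homogeneous of degree one.

Fix $\eps\in(0,1/5]$. Constants in this section and the next may depend on $\eps$. Let $y\in\Omega_R$, suppose that $\rho=1+d(y)$ is large, and translate $y$ to $0$. Write $V=V_\eps$ and $w=w_0$. Since $\rho\leq CR$, \eqref{eq:dder} gives
\begin{equation}\label{eq:slow}
|X^\alpha\partial_z^\beta V|+|X^\alpha\partial_z^\beta\chi|\leq C_{\alpha\beta}\,\rho^{-|\beta|}\chi .
\end{equation}
We use the parameters
\[
\theta=\rho^{1/100},\qquad \kappa=\theta^{10}/\rho,\qquad T=\rho\theta .
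\]
A frequency $\tau_0$ is called \emph{good} if $|\tau_0|\leq\theta$ and $b(\tau_0)\geq1/\theta$. Fix an even function $0\leq\vartheta\in C_c^\infty$ of the frequency whose integer translates sum to $1$.

\begin{proposition}\label{prop:esc}
Let $\tau_0$ be good, and let $s\in\mathbb C$ satisfy $|s|\leq1$ and $\delta:=-{\rm Im}\,s\geq1/\theta$. Put
\[
L=H+V+s\chi,\qquad u(t)=e^{-itL}\,\vartheta\Big(\frac{\tau-\tau_0}\kappa\Big)w .
\]
Then, uniformly in $R$, $y$, $\tau_0$ and $s$,
\[
\|u(t)\|_{L^2(\{|z|\leq\rho\theta^{-4}\})}=\negl\qquad\text{for }\rho/\theta\leq t\leq T .
\]
The same holds for $L=H$.
\end{proposition}

The proof occupies the rest of this section. For $L=H$ one simply deletes all terms containing $V$ or $\chi$. We write
\[
W=V+s\chi,\qquad J_0=J_{\tau_0},\qquad Z=(\tau-\tau_0)/\kappa .
\]
The function $u(0)$ is the convolution of $w$, in the variable $z$, with a modulated Schwartz function of width $1/\kappa$ and bounded $L^1$ norm. Therefore
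\begin{equation}\label{eq:init}
\|(1+|x|+\kappa|z|)^jX^\alpha Z^\beta u(0)\|\leq C_{j\alpha\beta}.
\end{equation}

For $\omega=1$ or $\omega=\chi^{1/2}$, the operator $(\omega L\omega^{-1})^k-H^k$ has order at most $2k-1$ in $X$, with bounded coefficients. So \eqref{eq:Fol} and interpolation give
\begin{equation}\label{eq:equiv}
\sum_{|\alpha|\leq2k}\|\omega X^\alpha v\|\asymp\sum_{j\leq k}\|\omega L^jv\| .
\end{equation}
In particular all $X^\alpha u(t)$ belong to $L^2$. The commutator of $L$ with a polynomial has polynomial coefficients of lower homogeneous degree. By induction on the degree, $u(t)$ is a Schwartz function, which justifies the computations below.

\subsection{Confinement}
Let $\Pi$ be the orthogonal projection onto the range of $J_0$. Put
\[
x_\perp=\Pi x,\qquad q=\tfrac12J_0x,\qquad \varrho=\theta^{12}.
\]
A \emph{word} is a product of components of $P$, $Z$, $x_\perp/\varrho$ and $q/\varrho$. A family of functions $v$ is \emph{confined} if $\|Bv\|\leq C_B$ for each word $B$, uniformly in all parameters and in $t\in[0,T]$.

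\begin{lemma}\label{lem:conf}
The function $u(t)$ is confined.
\end{lemma}

\begin{proof}
Suppose that $(i\partial_t-L)v=f_1+f_2$ on $[0,T]$. Then
\[
\frac{d}{dt}\|v\|^2+2\delta\|\chi^{1/2}v\|^2\leq2|\langle v,f_1+f_2\rangle| ,
\]
and consequently
\begin{equation}\label{eq:energy}
\|v\|_{L^\infty_tL^2}+\delta^{1/2}\|\chi^{1/2}v\|_{L^2_tL^2}
\leq C\big(\|v(0)\|+\|f_1\|_{L^1_tL^2}+\delta^{-1/2}\|\chi^{-1/2}f_2\|_{L^2_tL^2}\big).
\end{equation}
Call $v$ \emph{admissible} if, for each $\alpha$, the left side of \eqref{eq:energy} with $X^\alpha v$ in place of $v$ is uniformly bounded.

Applying \eqref{eq:energy} to $L^jv$ and using \eqref{eq:equiv}, we obtain the following rule. Suppose that all $X^\alpha v(0)$ are bounded in $L^2$, and that $(i\partial_t-L)v$ is a linear combination, with bounded coefficients, of terms
\begin{equation}\label{eq:terms}
T^{-1}X^\alpha v'\qquad\text{and}\qquad\delta\,h\,v',
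\end{equation}
where $v'$ is admissible and $|X^{\alpha'}h|\leq C_{\alpha'}\chi$ for all $\alpha'$. Then $v$ is admissible.

Fix $j$, and consider the guiding centre coordinate
\[
Y=\theta^{-11}\big(P_j-(J_0x)_j\big).
\]
It commutes with $Z$ and with $P_j$. Since $\kappa\theta^{-11}=1/T$, \eqref{eq:comm} gives
\[
i[H,Y]=2T^{-1}(J_ZP)_j,\qquad [Y,P_k]=-iT^{-1}J_Ze_j\cdot e_k .
\]
By \eqref{eq:slow}, each commutation of $W$ with $Y$ or with a component of $Z$ gains a factor at most $\theta^{-10}\leq\delta$.

Hence $(i\partial_t-L)Z^\beta Y^ku=[Z^\beta Y^k,L]u$ is a combination of terms \eqref{eq:terms} with $v'=Z^{\beta'}Y^{k'}u$. In each term either $k'<k$, or $k'=k$ and $|\beta'|<|\beta|$. By \eqref{eq:init} and induction, first on $k$ and then on $|\beta|$, all the functions $Z^\beta Y^ku$ are admissible.

Now $\theta^{-11}(J_0x)_j=\theta^{-11}P_j-Y$, and the $X$-derivatives of this function are bounded. Therefore
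\[
\big\|\,|\theta^{-11}J_0x|^kX^\alpha Z^\beta u(t)\big\|\leq C_{k\alpha\beta}.
\]
Since $\tau_0$ is good, $|x_\perp|\leq\theta|J_0x|$. Reordering the factors of a word produces only bounded constants, so the lemma follows.
\end{proof}

If $v$ is confined and $B$ is a word, then
\[
\|Bv\|^2\leq\|v\|^{2-2/k}\langle v,(B^*B)^kv\rangle^{1/k}\leq C_k\|v\|^{2-2/k}
\]
for every $k$. By Young's inequality,
\begin{equation}\label{eq:interp}
\|Bv\|\leq\theta\|v\|+\negl .
\end{equation}

\subsection{Escape in a central direction}
Let $\zeta=\tau_0\cdot z$, so that $X\zeta=q$. The idea is that $\zeta+\frac12x_\perp\cdot P$ increases at the rate $|\Pi P|^2$, up to small errors. This rate is positive by the uncertainty principle.

\begin{proof}[Proof of Proposition~\ref{prop:esc}]
Put
\[
\sigma=\frac{\theta^9}\rho,\qquad \varsigma=\sigma\Big(\zeta-\frac t\theta+\frac\rho{2\theta^2}\Big),\qquad
a=\frac{e^\varsigma}{1+e^\varsigma},\qquad v=\frac{u}{1+e^\varsigma}.
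\]
Since $\sigma\varrho\leq1$ and $\sigma|\tau_0|\leq\kappa$, the function $v$ is confined. By \eqref{eq:slow}, so is $\chi^{1/2}v$.

We write $\langle A\rangle=\langle v,Av\rangle$. The letter $\Err$ denotes any finite sum of words multiplied on the left by uniformly bounded functions. By \eqref{eq:interp},
\begin{equation}\label{eq:R}
|\langle\Err\rangle|\leq C\theta\|v\|^2+\negl .
\end{equation}

For a real vector-valued function $f$, let $S(f)=\frac12(f\cdot P+P\cdot f)$. Conjugation by the weight turns $P$ into $P-i\sigma aq$. Thus
\begin{equation}\label{eq:v}
\partial_tv=\big(-iL-2\sigma S(aq)+\sigma\theta^{-1}a+i\sigma^2a^2|q|^2\big)v ,
\end{equation}
and
\begin{equation}\label{eq:mass}
\frac d{dt}\|v\|^2=-2\delta\|\chi^{1/2}v\|^2-4\sigma\langle S(aq)\rangle+2\sigma\theta^{-1}\langle a\rangle .
\end{equation}

To cancel the middle term we use $A=S(ax_\perp)$. We have $Xa=\sigma a(1-a)q$ and
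\[
x_\perp\cdot J_\tau P=-2q\cdot P-\kappa\,J_Zx_\perp\cdot P .
\]
Since $\kappa\leq\sigma\varrho$, it follows from \eqref{eq:comm} that
\begin{equation}\label{eq:virial}
i[H,A]=2\,\Pi P\cdot a\,\Pi P-4S(aq)+\sigma\varrho^2\Err .
\end{equation}

Choose orthonormal vectors $e,e'$ in the range of $J_0$ with $J_0e=\|J_0\|e'$. Put $P_e=e\cdot P$ and $P_{e'}=e'\cdot P$. By \eqref{eq:comm},
\[
0\leq(P_e+iP_{e'})\,a\,(P_e-iP_{e'})=P_eaP_e+P_{e'}aP_{e'}-\|J_0\|a+\sigma\varrho\,\Err .
\]
As $\|J_0\|\geq1/\theta$, we conclude that
\begin{equation}\label{eq:unc}
\langle\Pi P\cdot a\,\Pi P\rangle\geq\theta^{-1}\langle a\rangle-C\sigma\varrho\theta\|v\|^2-\negl .
\end{equation}

Next we differentiate $\langle A\rangle$. The term $\partial_tA$ and the last three terms of \eqref{eq:v} contribute $\sigma\varrho^2\langle\Err\rangle$. The potential contributes
\[
-\langle a\,x_\perp\cdot X({\rm Re}\,W)\rangle-2\delta\langle\chi^{1/2}v,A\chi^{1/2}v\rangle .
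\]
By \eqref{eq:slow}, and by \eqref{eq:interp} applied to $\chi^{1/2}v$, this is at most $C\varrho\theta\|\chi^{1/2}v\|^2+\negl$ in absolute value. Together with \eqref{eq:R}, \eqref{eq:virial} and \eqref{eq:unc}, this gives
\begin{equation}\label{eq:A}
\frac d{dt}\langle A\rangle\geq2\theta^{-1}\langle a\rangle-4\langle S(aq)\rangle-C\sigma\varrho^2\theta\|v\|^2-C\varrho\theta\|\chi^{1/2}v\|^2-\negl .
\end{equation}

Let $\mathcal E=\|v\|^2-\sigma\langle A\rangle$. We have $\sigma\varrho\theta=\theta^{-78}$, which is much smaller than $\delta$. So the absorption in \eqref{eq:mass} dominates the boundary error in \eqref{eq:A}, and
\[
\frac{d\mathcal E}{dt}\leq C\sigma^2\varrho^2\theta\|v\|^2+\negl,\qquad
\big|\mathcal E-\|v\|^2\big|\leq\tfrac12\|v\|^2+\negl .
\]
Since $\sigma^2\varrho^2\theta T=\theta^{-56}$, Gronwall's lemma gives $\|v(t)\|\leq C\|v(0)\|+\negl$ on $[0,T]$.

Where $|z|\leq\rho\theta^{-4}$, we have $|\zeta|\leq\rho\theta^{-3}$. In this region $\varsigma\geq\theta^7/4$ at $t=0$, and outside it $u(0)$ is $\negl$ by \eqref{eq:init}. Hence $\|v(0)\|=\negl$. For $t\geq\rho/\theta$ we have $\varsigma\leq0$ in the same region, so $|u|\leq2|v|$ there. The proposition is proved.
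\end{proof}

\section{Averaging over the surface potential}

Let $e_{\eps,s}(E,y)=\one_{(-\infty,E)}(L_{\eps,s})(y,y)$. Finite propagation speed alone determines this function up to $O(1/d(y))$, which just fails to be integrable. After averaging in $s$ we gain a power.

\begin{proposition}\label{prop:av}
Let $0<\eps\leq1/5$, and let $0\leq g\in C_c^\infty((-1,1))$ satisfy $\int g=1$. There is a constant $C$ such that, for $R\geq1$, $y\in\Omega_R$ and $E\in[1,2]$,
\[
\Big|\int g(s)\,e_{\eps,s}(E,y)\,ds-c_0E^{Q/2}\Big|\leq C(1+d(y))^{-1-\frac1{200n}} .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rough} we may assume that $\rho$ is large. We keep the notation of Section~\ref{sec:prop}.

\emph{Step 1: Decomposition of the coherent state.} Let $w_{\rm g}$ be the sum of $\vartheta((\tau-\tau_0)/\kappa)w$ over the good points $\tau_0$ of the lattice $\kappa\mathbb Z^{\dim\mathfrak g_2}$. The number of terms is bounded by a power of $\rho$. Put $w_{\rm b}=w-w_{\rm g}$. Both functions are real. Moreover, $w_{\rm b}$ is obtained from $w$ by a multiplier with values in $[0,1]$ that is supported in
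\[
\{|\tau|\geq\theta/2\}\cup\{b(\tau)\leq2/\theta\}.
\]

Let $\mu$ and $\mu_{\rm b}$ be the spectral measures of $w$ and $w_{\rm b}$ for $L_{\eps,s}$, averaged against $g(s)\,ds$. Let $\mu^0$ and $\mu^0_{\rm b}$ be their spectral measures for $H$. The measure $\mu^0=c_0e^{-2\lambda}d(\lambda^{Q/2})$ has bounded density. We claim that
\begin{equation}\label{eq:dens}
d\mu^0_{\rm b}/d\lambda\leq C\theta^{-1/n}.
\end{equation}

Let $\mathfrak m$ be $e^{2\lambda}$ times the joint spectral measure of $w$ for $(H,\tau)$, so that $\int|f|^2d\mathfrak m=\|f(H,\tau)\delta_0\|^2$. This measure is homogeneous of degree $Q/2$. It is supported in $\{|\tau|\leq C\lambda\}$, because $H\geq\|J_\tau\|$ by \eqref{eq:comm}. So it is the image of $d(\lambda^{Q/2})\otimes\mathfrak m_1$ under $(\lambda,\tau')\mapsto(\lambda,\lambda\tau')$, where $\mathfrak m_1$ is a finite measure on $\{|\tau'|\leq C\}$.

The $\tau$-marginal of $e^{-2\lambda}\mathfrak m$ has bounded density, since $w$ is a Schwartz function. Hence
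\[
\mathfrak m_1\{b\leq\eta\}\leq\mathfrak m\{\lambda\leq1,\ b(\tau)\leq\eta\}\leq C\,\big|\{|\tau|\leq C,\ b(\tau)\leq\eta\}\big|\leq C\eta^{1/n}.
\]
For the last inequality, take a minor of $J_\tau$ of size $n_0$ that does not vanish identically. It is a polynomial of degree at most $n$, and it is $O(\eta)$ on the set in question. Thus the density of $\mu_{\rm b}^0$ is at most
\[
C\lambda^{Q/2-1}e^{-2\lambda}\big((\theta\lambda)^{-1/n}+\one_{\{\lambda\geq\theta/C\}}\big),
\]
which proves \eqref{eq:dens}.

\emph{Step 2: Short times.} Let $T_0=\rho\theta^{-1/(2n)}$, and let $u$ be one of $w,w_{\rm g},w_{\rm b}$. For $|t|\leq T_0$, the function $e^{-itH}u$ is $\negl$ in $L^2(\G\setminus B(0,c_1\rho))$. For $u=w$ this is \eqref{eq:tail}. The multiplier defining $w_{\rm g}$ commutes with $H$. Up to $\negl$, it is a superposition of central translations with $|z|\leq\rho$, and these move points by $O(\sqrt\rho)$. This gives the claim for $w_{\rm g}$ and $w_{\rm b}$.

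Put $\mu'=\mu-\mu_{\rm b}$ and $\mu'^0=\mu^0-\mu^0_{\rm b}$. By \eqref{eq:Duh}, the Fourier transforms satisfy
\begin{equation}\label{eq:short}
|\widehat{\mu_{\rm b}}(t)-\widehat{\mu^0_{\rm b}}(t)|+|\widehat{\mu'}(t)-\widehat{\mu'^0}(t)|\leq C|t|\rho^{-4}\qquad(|t|\leq T_0).
\end{equation}

\emph{Step 3: Long times.} Since the operators and the vectors are real,
\[
\widehat{\mu'}(t)=\int g(s)\,\langle w+w_{\rm b},e^{-itL_{\eps,s}}w_{\rm g}\rangle\,ds .
\]
Let $\tilde g$ be an almost analytic extension of $g$ supported in the unit disc, so that $\bar\partial\tilde g=O(|{\rm Im}\,s|^\infty)$. For $t\geq0$, the map $s\mapsto e^{-it(H+V+s\chi)}$ is entire, and its values are contractions for ${\rm Im}\,s\leq0$. By Stokes' formula,
\[
\int_\R g(s)\,e^{-it(H+V+s\chi)}\,ds=-2i\iint_{{\rm Im}\,s<0}\bar\partial\tilde g(s)\,e^{-it(H+V+s\chi)}\,d^2s .
\]
The strip ${\rm Im}\,s>-1/\theta$ contributes $\negl$. Elsewhere, Proposition~\ref{prop:esc} applies to each term of $w_{\rm g}$. By \eqref{eq:init}, $w+w_{\rm b}$ is $\negl$ outside $\{|z|\leq\rho\theta^{-4}\}$. Therefore $\widehat{\mu'}(t)=\negl$ for $T_0\leq t\leq T$.

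The case $L=H$ of Proposition~\ref{prop:esc} gives the same bound for $\widehat{\mu'^0}$. Negative times follow by complex conjugation. With \eqref{eq:short}, we obtain
\begin{equation}\label{eq:long}
|\widehat{\mu'}(t)-\widehat{\mu'^0}(t)|\leq C|t|\rho^{-4}\qquad(|t|\leq T).
\end{equation}

\emph{Step 4: Conclusion.} We use Esseen's smoothing inequality \cite[Section XVI.3]{Fe}. Let $\Delta$ be the difference of the distribution functions of two positive measures of equal mass, the second having density at most $m$. Let $k_T$ be the Fej\'er kernel with spectrum in $[-T,T]$. Then
\[
\|\Delta\|_\infty\leq2\|\Delta*k_T\|_\infty+Cm/T .
\]
Also, for any signed measure $d\Delta$ of mass zero, $\|\Delta*k_T\|_\infty\leq\int_{-T}^T|\widehat{d\Delta}(t)|\,dt/|t|$.

Let $\Delta_{\rm b}$ and $\Delta$ be the distribution functions of $\mu_{\rm b}-\mu_{\rm b}^0$ and $\mu-\mu^0$. The inequality at scale $T_0$, with \eqref{eq:dens} and \eqref{eq:short}, gives
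\[
\|\Delta_{\rm b}\|_\infty\leq CT_0\rho^{-4}+C\theta^{-1/n}/T_0\leq C\rho^{-1}\theta^{-1/(2n)} .
\]
At scale $T$, with \eqref{eq:long}, it gives
\[
\|\Delta\|_\infty\leq2\|\Delta_{\rm b}\|_\infty+CT\rho^{-4}+C/T\leq C\rho^{-1}\theta^{-1/(2n)} .
\]
Finally, by \eqref{eq:heat},
\[
\int g(s)\,e_{\eps,s}(E,0)\,ds-c_0E^{Q/2}=\int_{[-1,E)}e^{2\lambda}\,d(\mu-\mu^0)(\lambda)+O(\rho^{-4}).
\]
An integration by parts finishes the proof.
\end{proof}

\section{Lower and upper bounds}

\subsection{Comparison with the surface potential}
We now show that a weak potential $\pm s_0\chi$ absorbs the error made in replacing the boundary condition by $V_\eps$, except on a subspace of small dimension.

\begin{proposition}\label{prop:comp}
Let $0<s_0<1/2$. There is a function $\omega(\eps)$, tending to $0$ as $\eps\to0$, such that for small $\eps$, $R\geq R(\eps)$ and $E\in[1,2]$,
\[
\mathcal N(L_{\eps,s_0},E)-\omega(\eps)R^{Q-1}\leq N^\#(ER^2)\leq\mathcal N(L_{\eps,-s_0},E)+\omega(\eps)R^{Q-1}.
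\]
\end{proposition}

\begin{proof}
Let $(A,B)$ be $(L_{\eps,s_0},L_{0,s_0})$ for the first inequality and $(L_{0,0},L_{\eps,0})$ for the second. In both cases $A,B\geq0$, and we have to prove that
\begin{equation}\label{eq:AB}
\mathcal N(A,E)\leq\mathcal N(B-s_0\chi,E)+\omega(\eps)R^{Q-1}.
\end{equation}

Fix a real function $F$ of range $1$ that is positive on $[0,2]$. Then $F_E(\lambda)=(\lambda-E)F(\lambda)^2$ has range $2$. Put
\[
\mathcal D_1=F(B)-F(A),\qquad\mathcal D_2=F_E(B)-F_E(A).
\]
The operators $A$ and $B$ coincide in $\{d>1\}$. Hence $\mathcal D_i=\one_\Lambda\mathcal D_i\one_\Lambda$, where $\Lambda=\{d\leq C\}$ with a fixed $C$.

Let $\mathcal H$ be the spectral subspace of $A$ for $(-\infty,E)$. Choose $\tilde F\in C_c^\infty(\R)$ with $\tilde FF=1$ on $[0,2]$. By \eqref{eq:range},
\[
\|\one_\Lambda\tilde F(A)\one_{\{d\geq2^j\}}\|\leq C2^{-3j}.
\]
Since $\chi^{-1/2}\leq C(1+d_+)^2$, the operator $\one_\Lambda\tilde F(A)\chi^{-1/2}$ has norm at most some $C_2\geq1$, independent of $R$ and $\eps$. Therefore
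\begin{equation}\label{eq:C2}
\|\one_\Lambda u\|\leq C_2\|\chi^{1/2}F(A)u\|\qquad(u\in\mathcal H).
\end{equation}

Let $\eta=s_0/(4C_2^2)$. By \eqref{eq:wall}, $\|\mathcal D_i\one_{\G\setminus\Omega_R}\|\leq C\sqrt\eps\leq\eta/2$ for small $\eps$. So the spectral subspace of $|\mathcal D_i|$ for $(\eta,\infty)$ has dimension at most $4\eta^{-2}\|\mathcal D_i\one_{\Omega_R}\|^2_{\rm HS}$. By Proposition~\ref{prop:smooth}(3), the sum of the two dimensions is at most $\omega(\eps)R^{Q-1}$ for large $R$, with $\omega(\eps)\to0$. This is uniform in $E$, because $F_E$ is affine in $E$.

Let $u\in\mathcal H\setminus\{0\}$ be orthogonal to both subspaces. They consist of functions supported in $\Lambda$, so $\|\mathcal D_iu\|\leq\eta\|\one_\Lambda u\|$. Put $v=F(B)u$. By \eqref{eq:C2}, $\|\chi^{1/2}v\|\geq\|\one_\Lambda u\|/(2C_2)$. Consequently,
\[
\langle v,(B-s_0\chi-E)v\rangle=\langle u,F_E(A)u\rangle+\langle u,\mathcal D_2u\rangle-s_0\|\chi^{1/2}v\|^2\leq\langle u,F_E(A)u\rangle<0 .
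\]
In particular $u\mapsto v$ is injective, and the variational principle gives \eqref{eq:AB}.
\end{proof}

\subsection{The exterior term}
Let $0<\eps\leq1/5$. Since $V_\eps=1/\eps$ outside a compact set, the spectrum of $L_{\eps,s}$ below $2$ consists of finitely many eigenvalues. Let $u$ be a corresponding eigenfunction.

Take a function $\psi$ of $d$ with $\psi=1$ for $d\leq-2\sqrt\eps$, $\psi=0$ for $d\geq-\sqrt\eps$, and $|X\psi|^2\leq C/\eps$. The IMS formula gives $(\eps^{-1}-3)\|\psi u\|^2\leq\|\,|X\psi|u\|^2$. Hence
\[
\int_{\{d\leq0\}}|u|^2\leq C\int_{\{-2\sqrt\eps\leq d\leq0\}}|u|^2 .
\]
The last set has volume at most $C\sqrt\eps R^{Q-1}$. Summing over the eigenfunctions and using Lemma~\ref{lem:rough}, we get, for $E\leq2$ and with $C$ independent of $\eps$,
\begin{equation}\label{eq:ext}
0\leq\mathcal N(L_{\eps,s},E)-\int_{\Omega_R}e_{\eps,s}(E,y)\,dy\leq C\sqrt\eps\,R^{Q-1}.
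\end{equation}

\subsection{The boundary term}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta_-$ and $\beta_+$ be the lower and upper limits, as $\lambda\to\infty$, of
\[
\lambda^{-(Q-1)/2}\big(N^\#(\lambda)-c_0|\Omega|\lambda^{Q/2}\big).
\]
For $\eps$ and $g$ as in Proposition~\ref{prop:av}, define
\[
I_R(E)=R^{1-Q}\int_{\Omega_R}\Big(\int g(s)\,e_{\eps,s}(E,y)\,ds-c_0E^{Q/2}\Big)\,dy .
\]
By that proposition, $I_R$ is bounded on $[1,2]$, uniformly in $R$.

If $y_R$ approaches $(p,t)$, the averaged spectral measure at $y_R$ converges vaguely, by Lemmas~\ref{lem:rough} and \ref{lem:conv}. The limit has countably many atoms. By Fubini's theorem, almost every $E$ is a continuity point for almost every $(p,t)$. For such $E$, Lemma~\ref{lem:layer} and Proposition~\ref{prop:av} show that $I_R(E)$ has a limit $I(E)$.

Fix $f\in C_c^\infty(\R)$ that equals $1$ on $[-1,1]$, is non-increasing on $[1,2]$, and vanishes on $[2,\infty)$. By dominated convergence,
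\begin{equation}\label{eq:I}
\int_1^2|f'(E)|\,I(E)\,dE=\int g(s)\,\mathcal B_{\eps,s}(f)\,ds .
\end{equation}
Put $c_f=\int_1^2|f'(E)|E^{(Q-1)/2}\,dE>0$. By Proposition~\ref{prop:smooth}(2), $\mathcal B_{0,0}(f)=c_f\,C^\#(\Omega)$.

\emph{Lower bound.} Take $g$ supported in $(s_0,2s_0)$. The number $\mathcal N(L_{\eps,s},E)$ is non-increasing in $s$. So Proposition~\ref{prop:comp} and \eqref{eq:ext} give, for almost every $E\in[1,2]$,
\[
\beta_-E^{(Q-1)/2}\geq I(E)-\omega(\eps).
\]
Integrating against $|f'|$ and using \eqref{eq:I}, we find
\[
c_f\,\beta_-\geq\int g(s)\,\mathcal B_{\eps,s}(f)\,ds-\omega(\eps).
\]
Let $\eps\to0$ and then $s_0\to0$. Proposition~\ref{prop:smooth}(1) yields $\beta_-\geq C^\#(\Omega)$.

\emph{Upper bound.} Take $g$ supported in $(-2s_0,-s_0)$. The same steps give
\[
c_f\,\beta_+\leq\int g(s)\,\mathcal B_{\eps,s}(f)\,ds+\omega(\eps)+C\sqrt\eps .
\]
The same limits yield $\beta_+\leq C^\#(\Omega)$, and the theorem is proved.
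\end{proof}

\section{Proof of Corollary~\ref{cor:main}}\label{sec:cor}

The Dirichlet heat kernel of a half-space is dominated by that of $\G$. So, for $\nu\cdot x(y)=t$,
\[
K^D_\nu(t)\leq\int_{\{\nu\cdot x>0\}}h_{1/2}(y^{-1}y')^2\,dy'<h_1(0).
\]
Hence $c^D(\nu)<0$. The horizontal perimeter of $\Omega$ is positive, since otherwise $X\one_\Omega=0$ and $\one_\Omega$ would be constant. This proves the first assertion.

In $\mathbb H^1$ we may take $\nu=(1,0)$ by rotation invariance. After a change of the variable $z$, we have $X_1=\partial_{x_1}$ and $X_2=\partial_{x_2}+x_1\partial_z$. Let $k^\#_{b,\xi}(t)$ be the diagonal heat kernel, at time $b$, of $-\partial_t^2+(t-\xi)^2$ on $\R_+$. Let $k_{b,\xi}(t)$ be that on $\R$. A Fourier transformation in $(x_2,z)$ and a scaling give
\[
K^\#_\nu(t)-h_1(0)=\frac1{2\pi^2}\int_0^\infty\int_\R b\,\big(k^\#_{b,\xi}-k_{b,\xi}\big)(\sqrt b\,t)\,d\xi\,db .
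\]
The functions $k-k^D$ and $k^N-k^D$ are non-negative. By Section~\ref{sec:half}, applied to a ball, the left side is integrable in $t$ for both conditions. So the triple integral converges absolutely.

We integrate in $t$ first and pair $\xi$ with $-\xi$. This gives
\[
\Gamma(\tfrac52)\,c^\#(\nu)=\frac1{2\pi^2}\int_0^\infty\int_0^\infty\sqrt b\,\sum_j\big(e^{-b\mu_j^\#(\xi)}-e^{-b(2j-1)}\big)\,db\,d\xi .
\]
By the min-max principle all terms have the same sign. Termwise integration in $b$ gives the second assertion.\qed

\section{Proof of Theorem~\ref{thm:Riesz}}

The interior estimate below is the wave equation argument used in the Euclidean case in \cite{FL}.

Let $y\in\Omega_R$ and $\rho=1+d(y)$. Let $\mu$ and $\mu^0$ be the even extensions to $\R$ of the spectral measures at $y$ of $\sqrt{L_{0,0}}$ and $\sqrt H$. Then $d\mu^0=C|k|^{Q-1}dk$. For large $\rho$, finite propagation speed shows that the Fourier transforms of $\mu$ and $\mu^0$ agree on $(-c\rho,c\rho)$. Testing against a non-negative Schwartz function with spectrum in this interval, we obtain
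\[
\mu([k,k+1/\rho])\leq C\rho^{-1}(1+|k|)^{Q-1}.
\]

Let $\gamma\geq0$ and $f(k)=(1-k^2)^\gamma\one_{\{|k|<1\}}$. Let $f_\rho=f*\rho\psi(\rho\,\cdot)$, where $\hat\psi\in C_c^\infty((-c,c))$ equals $1$ near $0$. Then $\int f_\rho\,d\mu=\int f_\rho\,d\mu^0$. All moments of $\psi$ of positive order vanish, so Taylor's formula gives
\[
|f(k)-f_\rho(k)|\leq C_j\,\rho^{-\gamma}\big(1+\rho\,\big||k|-1\big|\big)^{-j}\qquad(j\in\mathbb N).
\]
Summing over intervals of length $1/\rho$, we get
\begin{equation}\label{eq:Riesz}
\Big|\int f\,d(\mu-\mu^0)\Big|\leq C\rho^{-1-\gamma}.
\end{equation}
For bounded $\rho$, this follows from Lemma~\ref{lem:rough}.

For $\gamma=0$, integration of \eqref{eq:Riesz} over $\Omega_R$, with $R=\sqrt\lambda$, gives the last assertion of the theorem.

For $\gamma>0$ the function $f$ is continuous. So \eqref{eq:Riesz} and Lemmas~\ref{lem:layer} and \ref{lem:conv} give an expansion of the stated form, with the stated first coefficient and some second coefficient. On the other hand, Proposition~\ref{prop:smooth}(2) gives, as $t\to0$,
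\[
\sum_je^{-t\lambda^\#_j}=h_1(0)|\Omega|\,t^{-Q/2}+\Gamma\big(\tfrac{Q+1}2\big)\,C^\#(\Omega)\,t^{-(Q-1)/2}+o\big(t^{-(Q-1)/2}\big).
\]
The Laplace transform of $\sum_j(\lambda-\lambda_j^\#)_+^\gamma/\Gamma(\gamma+1)$ is $t^{-\gamma-1}\sum_je^{-t\lambda_j^\#}$. Comparing the two expansions identifies the second coefficient.\qed

\appendix
\section{The rough bound in Lemma~\ref{lem:rough} is uniform}

We use the following result \cite[Corollary 2.4.3]{Da}. Suppose that a Dirichlet form $\mathcal Q$ satisfies
\begin{equation}\label{eq:p}
\|v\|_p^2\leq C\big(\mathcal Q(v)+\|v\|_2^2\big)
\end{equation}
for some $p>2$. Then, for $0<t\leq1$, its semigroup maps $L^2$ to $L^\infty$ with norm at most $C't^{-p/(2p-4)}$, where $C'$ depends only on $C$ and $p$.

It suffices to prove such a semigroup bound uniformly for $s=0$. Indeed, the potential $s\chi$ changes the heat kernel by a factor at most $e^t$. Integration in $t$ then shows that $(2+L)^{-M}$ is uniformly bounded from $L^2$ to $L^\infty$ for large $M$, and this gives the lemma.

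In the Dirichlet case, and for $H$ itself, \eqref{eq:p} with $p=2^*$ follows from \eqref{eq:Fol}, since $V_\eps\geq0$. For $H^N_{\Omega_R}$ it follows from \eqref{eq:Sob} by dilation, since $R\geq1$.

It remains to treat $\#=N$ and $\eps>0$. Let $\mathcal Q$ be the Dirichlet form \eqref{eq:gsr} in $L^2(m_\eps^2\,dy)$, and suppose that $\mathcal Q(v)+\int m_\eps^2|v|^2\leq1$. Since $m_\eps=1$ in $\Omega_R$, the function $v$ is uniformly bounded in $L^p(\Omega_R)$ for $2\leq p\leq2^*$. Outside $\Omega_R$ we have $U_\eps=1/\eps$, and everywhere $\eps\leq m_\eps\leq1$. By \eqref{eq:Fol}, it follows that
\[
\int_{\G\setminus\Omega_R}m_\eps^2|v|^2\leq\eps,\qquad\int_\G m_\eps^2|v|^{2^*}\leq C\|Xv\|^{2^*}\leq C\eps^{-2^*}.
\]
Take $a=1/(1+2^*)$ and $p=2(1-a)+2^*a$. H\"older's inequality gives
\[
\int_{\G\setminus\Omega_R}m_\eps^2|v|^p\leq C\eps^{1-a-2^*a}=C .
\]
Thus \eqref{eq:p} holds in the weighted spaces, uniformly in $R$ and $\eps$. The map $v\mapsto m_\eps v$ is unitary onto $L^2(\G)$ and does not increase the $L^\infty$ norm. So the semigroup bound passes to $H+V_\eps$.\qed

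\end{document}
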